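\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\T{\mathbb{T}}
\newcommand\cP{\mathcal{P}}
\newcommand\cN{\mathcal{N}}
\newcommand\cL{\mathcal{L}}
\newcommand\cD{\mathcal{D}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\cB{\mathcal{B}}
\newcommand\cR{\mathcal{R}}
\newcommand\bc{\mathbf{c}}
\newcommand\bm{\mathbf{m}}
\newcommand\eps{\varepsilon}
\newcommand\avg{\operatorname{avg}}
\newcommand\lap{\lessapprox}

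\begin{document}

\title[Branching of finite energy solutions]{Spontaneous branching of finite energy solutions to the defocusing Schr\"odinger equation on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the defocusing equation $i\partial_tu+\Delta u=(1+|u|^2)^{\alpha/2}u$ on the round sphere $S^d$, $d\geq 6$, has finite energy solutions from which another solution branches off at every instant. This holds for every energy-subcritical and energy-critical $\alpha>0$. The solutions are continuous in $H^s$ for any prescribed $s<\frac{d-1}{4}$, conserve mass and energy, and can be taken arbitrarily close to any smooth solution that is odd under a reflection. The proof embeds in the equation an infinite chain of inverted pendulums, each of which is tipped over by the next.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the defocusing nonlinear Schr\"odinger equation
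\begin{equation}\label{NLS}
i\partial_t u+\Delta u=(1+|u|^2)^{\alpha/2}u
\end{equation}
on a closed Riemannian manifold of dimension $d$. Smooth solutions conserve the mass $\int|u|^2$ and the energy $\int |\nabla u|^2+\frac{2}{\alpha+2}(1+|u|^2)^{1+\alpha/2}$, so they stay bounded in $H^1$. The equation is energy-subcritical if $\alpha(d-2)<4$, and energy-critical if $\alpha(d-2)=4$. The basic question is whether, in this range, a datum of finite energy determines its evolution.

On $\R^d$, subcritical solutions are unique in $C_tH^1$ \cite{Kato}. On closed manifolds the question is tied to the loss of derivatives in Strichartz estimates. Burq, G\'erard and Tzvetkov \cite{BGT2} answered it positively on all closed surfaces, and for the cubic equation on all closed $3$-manifolds. Hani \cite{H1} proved the bilinear form of their estimates, which measures the interaction of a high frequency with a low one, and used it to go below the energy space on surfaces \cite{H2}. Larger powers have been treated on $S^3$ \cite{BGT3,PTW}, and the energy-critical equation is globally well-posed on tori of every dimension \cite{Kwak}.

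Spheres of high dimension behave differently. It was shown in \cite{BGT1} that on $S^6$ the flow is not \emph{uniformly} continuous on bounded sets of $H^1$, however small $\alpha$ is, and the $H^1$ theory in high dimensions is described as an open problem in \cite{BGT3}. (See \cite{QSZZ} for recent results of the same kind on $S^2$.) A failure of uniform continuity rules out Picard iteration, but it is compatible with well-posedness in the sense of Hadamard. We prove that the defocusing evolution is not even deterministic.

We write $S^d\subset\R^{d+1}$, and call a function \emph{odd} if it is odd in the coordinate $x_3$.

\begin{theorem}\label{main}
Let $d\geq 6$, $0<\alpha\leq 1$, $1\leq s<\frac{d-1}{4}$ and $3\leq q<\infty$, and put $\cB=H^s(S^d)\cap L^q(S^d)$. Let $u_0$ be a smooth odd solution of \eqref{NLS} on $[0,T]\times S^d$, for instance $u_0=0$. Then every neighborhood of $u_0$ in $C([0,T];\cB)$ contains odd solutions $u$ and $u^{t_0}$, $0\leq t_0<T$, of \eqref{NLS} such that:
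\begin{enumerate}
\item $u^{t_0}=u$ on $[0,t_0]$, but on no interval $[0,t_1]$ with $t_1>t_0$;
\item all these solutions conserve mass and energy;
\item both $u$ and $u^{t_0}$ are limits of smooth solutions in $C([t_0,T];\cB)$.
\end{enumerate}
\end{theorem}

Since $\frac4{d-2}\leq1$, all subcritical powers and the critical power are covered. The regularity $\frac{d-1}4$ does not depend on $\alpha$ and is unbounded as $d$ grows. One cannot take $q=\infty$, because bounded solutions are unique by Gronwall's inequality in $L^2$. Finally, (2) and (3) show that neither the conservation laws nor approximation by smooth solutions selects a preferred evolution. In contrast with Christ's examples in negative Sobolev spaces \cite{Christ}, the nonlinearity here is an ordinary integrable function.

Every smooth odd datum has a smooth odd solution for a short time. The theorem therefore has the following immediate consequence.

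\begin{corollary}\label{dense}
Let $d\geq6$ and $0<\alpha\leq1$. There is a dense set of data in the odd subspace of $H^1(S^d)$, each of which has a continuum of solutions in $C([0,T];H^1)$ for every small $T>0$. Equivalently, this holds on a dense subset of $H^1_0$ for the Dirichlet problem on the hemisphere.
\end{corollary}

\subsection{The mechanism}
A spherical harmonic of degree $K$ can concentrate within distance $K^{-1/2}$ of a great circle. If its amplitude is $A$, its $H^1$ norm is $AK^{1-\frac{d-1}4}$. For $d\geq6$ it can thus have large amplitude and small energy. This is the observation behind \cite{BGT1}.

In the defocusing case a single such beam is stable. We create an instability by adding six small beams in resonance, whose exchange of mass obeys the equation of a pendulum. We superpose such clusters, called \emph{levels}, at frequencies $K_1\ll K_2\ll\cdots$, and balance every pendulum in its unstable position. The result is the solution $u$. Level $j+1$ acts on level $j$ as a potential supported near the great circle. When its pendulum falls, the strength of this potential changes with a definite sign, and the change tips over the pendulum of level $j$. The time this takes is a negative power of $K_j$. A disturbance at an arbitrarily high level therefore reaches the low levels in a short time.

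Several ingredients have precedents. That errors can travel in finite time from infinitely small scales to large ones is an idea of Lorenz \cite{Lorenz}. Lacunary data in which each scale controls the previous one were used, with a different mechanism, for the Navier--Stokes equations and a dyadic model of them in \cite{CP,Pal}. Pendulums generated by six-wave resonances appear in the work of Gr\'ebert and Thomann on the circle \cite{GT}. The balancing is a topological shooting argument, as in \cite{CMM}.

Section \ref{sec beams} constructs one level, and Section \ref{sec linear} shows that its pendulum is its only instability. In Section \ref{sec super} we control superpositions of levels, uniformly in their number. Theorem \ref{main} is proved in Section \ref{sec proof}, and Section \ref{sec further} contains some remarks.

\subsection{Notation}
All unknown functions are odd. We write $\|\cdot\|$ for the $L^2(S^d)$ norm, $\langle v,\psi\rangle=\int v\bar\psi$, and $\cP=i\partial_t+\Delta$. After multiplying $u$ by $e^{it}$, the equation reads
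$$
\cP u=F(u),\qquad F(u)=\big((1+|u|^2)^{\alpha/2}-1\big)u=\partial_{\bar u}G(u),\qquad G(0)=0 .
$$
The differential $F'(u)v=V(u)v+W(u)\bar v$ is symmetric for $\Re\langle\cdot,\cdot\rangle$, and $V\geq0$. We have $|F'(u)|\lesssim\min(|u|^2,|u|^\alpha)\leq|u|$, and all higher derivatives of $F$ are bounded. We shall use the identity
\begin{equation}\label{duality}
\frac{d}{dt}\Im\langle v,\psi\rangle=\Re\langle v,\cP\psi\rangle-\Re\langle \cP v,\psi\rangle .
\end{equation}

Put $\kappa=\frac1{100d}$ and $N=200d^2$. We choose, in this order, a small $\gamma>0$, a large integer $M$, and a large $K_1$. We set $K_{j+1}=K_j^M$. To a frequency $K=K_j$ we attach
$$
A=K^\gamma,\qquad \omega=A^\alpha,\qquad \eps=\omega^{-3/10},\qquad R=K^{1+\kappa},
$$
and we add the index $j$ when several levels are present. Constants in $\lesssim$ and $O(\cdot)$ may depend on $\gamma$, $M$ and the data of Theorem \ref{main}. They do not depend on $K_1$, on $j$, or on the number of levels. We write $f\lap g$ if $f\lesssim A^Cg$ with $C$ depending \emph{only on $d$}. Finitely many such $C$ occur. We take $\gamma$ so small that $A^C\leq K^{\kappa/100}$ for all of them, and that
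\begin{equation}\label{gamma}
\gamma<\min\Big(\frac{d-1}4-s,\ \frac{d-1}{2q}\Big).
\end{equation}
Likewise, $M$ is so large that $K_j^C\leq A_{j+1}$ for all such $C$.

\section{Resonant Beams}\label{sec beams}

\subsection{Harmonics near a great circle}
Write $x=(\zeta,y)$ with $\zeta=x_1+ix_2=|\zeta|e^{i\varphi}$ and $y=(x_3,\dots,x_{d+1})$. A function has \emph{charge} $m$ if $\partial_\varphi v=imv$. The \emph{mode} $(m,\nu)$ is the space of odd spherical harmonics of charge $m$ and degree $m+\nu+1$. It is nontrivial only if $\nu\geq0$. For $\nu=0$ it is nontrivial only if $m\geq0$, and it is then spanned by $x_3\zeta^m$. On the mode $(m,\nu)$, the operator $-\Delta$ equals
$$
\lambda(m,\nu)=(\tilde m+\nu)^2-\tfrac{(d-1)^2}{4},\qquad \tilde m=m+\tfrac{d+1}{2}.
$$

Let $X$ range over the rotation fields $X_{ij}=x_i\partial_j-x_j\partial_i$, $i<j$, other than $X_{12}=\partial_\varphi$. We write $X^\beta$ for a product of $|\beta|$ of them, and define
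$$
\cN=1-\sum X^2=1-\Delta+\partial_\varphi^2,\qquad \|v\|_{R,n}=\|v\|+R^{-n}\|\cN^nv\| .
$$
On each mode $\cN$ is a scalar which exceeds the degree, and which is $\gtrsim K\nu$ if $m\sim K$. Let $\tau v(\varphi)=\partial_{x_3}v(e^{i\varphi},0)$.

\begin{lemma}\label{sobolev}
For any $R\geq1$ and $d\leq n\leq N$,
\begin{align*}
\|X^\beta v\|&\lesssim R^{|\beta|/2}\|v\|_{R,n} &&(|\beta|\leq2n),\\
\|X^\beta v\|_{L^\infty}&\lesssim R^{\frac{|\beta|}2+\frac{d+1}4}\|v\|_{R,n} &&(|\beta|\leq 2n-d-1),\\
\|\tau v\|_{L^2(\T)}&\lesssim R^{\frac{d+1}4}\|v\|_{R,n}.
\end{align*}
\end{lemma}

\begin{proof}
The fields $X$ satisfy H\"ormander's condition, since $\partial_\varphi=\pm[X_{13},X_{23}]$. The maximal subelliptic estimate of Rothschild and Stein \cite{RS} gives $\|X^\beta v\|\lesssim\|\cN^iv\|$ for $|\beta|\leq2i$. The first bound follows, after one integration by parts when $|\beta|$ is odd.

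Near any point, some $d-1$ of the fields $X$ and one more rotation field form a frame. Apply the inequality $|f(0)|^2\lesssim\ell^{-1}\int_{|t|\leq\ell}(|f|^2+|\ell f'|^2)\,dt$ successively along their flows, with $\ell\sim R^{-1/2}$ for the first $d-1$ and $\ell\sim R^{-1}$ for the last. This averages over a region of volume $\sim R^{-(d+1)/2}$, and gives the second bound. For the third, note that $\tau v=x_1X_{13}v+x_2X_{23}v$ on the circle $y=0$. Argue in the same way with $d-1$ fields transverse to the circle, and integrate in $\varphi$.
\end{proof}

\subsection{Choice of the frequencies}
Indices $a,b$ run over $\{0,\dots,6\}$, and $e_a$ is the standard basis of $\Z^7$. For $n\in\Z^7$ put $[n]=\sum n_a$ and $|n|=\sum|n_a|$. Let $\sigma=(0,1,1,1,-1,-1,-1)$ and
$$
p=(0,\ P+r_1,\ P+r_2,\ P+r_3,\ P-r_1,\ P-r_2,\ P-r_3),\qquad r_1+r_2+r_3=0 .
$$
With powers taken componentwise,
\begin{equation}\label{moments}
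[\sigma]=\sigma\cdot p=\sigma\cdot p^2=0,\qquad \sigma\cdot p^3=6r_1r_2r_3 .
\end{equation}
Put $\cD_n=2\,n\cdot p^2-(n\cdot p)^2$.

\begin{lemma}\label{hexagon}
The integers $P,r_1,r_2$ can be chosen so that $p_1,\dots,p_6$ are positive and distinct, and:
\begin{enumerate}
\item if $[n]=2$, $|n|\leq M+2$ and $\cD_n$ is a square, then $n\in e_a+e_b+\Z\sigma$ for some $a,b$;
\item if $[n]=1$, $|n|\leq M+1$ and $n\cdot p^2=(n\cdot p)^2$, then $n\in e_a+\Z\sigma$ for some $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Hilbert's irreducibility theorem \cite[Ch.~3]{Serre}, a polynomial that is not a square takes square values on a set of integer points of density zero. For (1) it is therefore enough to treat the case where $\cD_n=\ell^2$ identically in $(P,r_1,r_2)$, with $\ell$ an integral linear form. Then $\ell\equiv n\cdot p$ mod $2$. So $\xi_\pm=\frac12(n\cdot p\pm\ell)$ are integral linear forms with $\xi_++\xi_-=n\cdot p$ and $\xi_+^2+\xi_-^2=n\cdot p^2$.

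Identify the form $tP+vr_1+v'r_2$ with the point $(t,v,v')\in\Z^3$. We have shown that $f(\xi_+)+f(\xi_-)=\sum n_af(p_a)$ for every polynomial $f$ of degree at most $2$. Let $Q=v^2-vv'+v'^2$. The points $p_a$ are the origin and the six points with $t=Q=1$. The polynomials $t(t-1)$, $(1-t)v$, $(1-t)v'$ and $Q-t$ vanish at all of them. The first shows that $t(\xi_\pm)\in\{0,1\}$, and the last shows that $Q(\xi_+)+Q(\xi_-)=t(\xi_+)+t(\xi_-)$.

If both values of $t$ are $0$, both points are the origin. If exactly one is $0$, the second and third polynomials show that this point is the origin, and the other has $Q=1$. If both are $1$, then $Q(\xi_\pm)=1$, because $Q$ does not represent $2$. Hence $\xi_+=p_a$ and $\xi_-=p_b$ for some $a,b$, and $n-e_a-e_b$ annihilates all quadratic polynomials. Its $0$th entry vanishes (test with $1-t$), and six points on a nondegenerate conic impose exactly five conditions on conics. So it is a multiple of $\sigma$.

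For (2), apply (1) to $n+e_0$. We get $p_a^2+p_b^2=(p_a+p_b)^2$, so that $a=0$ or $b=0$.
\end{proof}

We fix such a $p$. Note that $r_1r_2r_3\neq0$. Given integers $k$ and $\xi$, put
$$
m_a=k+\xi p_a,\qquad \bm=(m_a),\qquad \lambda_a=\lambda(m_a,0),\qquad \Omega_n=\sum n_a\lambda_a .
$$
By \eqref{moments}, $\sigma\cdot\bm=\Omega_\sigma=0$.

\begin{lemma}\label{pairs}
For large $K$ there are integers $k\in[K,2K]$ and $\xi\sim K^{49/50}$ with the following property. Let $[n]=2$ and $|n|\leq M$, and let two modes satisfy
$$
m+m'=n\cdot \bm,\qquad |\lambda(m,\nu)+\lambda(m',\nu')-\Omega_n|<K^{1/100}.
$$
Then $\nu=\nu'=0$, $n\in e_a+e_b+\Z\sigma$ and $(m,m')=(m_a+l,m_b-l)$, where either $l=0$, or $a=b$ and $|l|\leq K^{1/200}$.
\end{lemma}

\begin{proof}
Put $\varsigma=\nu+\nu'$, $r=m+\nu-m'-\nu'$ and $\Sigma=2k+d+1+\xi\, n\cdot p$. A direct computation turns the hypothesis into
$$
r^2+\varsigma(2\Sigma+\varsigma)-\xi^2\cD_n=h,\qquad h\in\Z,\quad |h|<2K^{1/100}.
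$$
By equidistribution we can choose $\xi$ so that $\xi\sqrt{\cD_n}$ is at distance $\gtrsim1$ from $\Z$ for each of the finitely many positive nonsquares $\cD_n$.

Suppose $\varsigma\geq1$. There are $O(\xi K^{1/100})$ choices of $(n,r,h)$. For each of them, $\varsigma$ divides the positive integer $\xi^2\cD_n-r^2+h$, and it determines $\Sigma$ and hence $k$. By the divisor bound this case occurs for at most $K^{99/100+o(1)}$ values of $k$. We choose a different $k$.

Suppose $\varsigma=0$. The choice of $\xi$ forces $\cD_n$ to be a square. By Lemma \ref{hexagon}, $n\in e_a+e_b+\Z\sigma$ and $\cD_n=(p_a-p_b)^2$. If $a\neq b$, then $r=\pm\xi(p_a-p_b)$. If $a=b$, then $r=2l$ with $4l^2<2K^{1/100}$.
\end{proof}

\subsection{The cluster}
Let $\eta=k^{-\frac{d-1}4}$. For $m=k+O(\xi)$ define $Y_m=c_mx_3\zeta^m$, with $c_m>0$ and $\|Y_m\|=\eta$. A beta integral gives
\begin{equation}\label{cm}
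c_m^2=c(d)\,\eta^2\,\frac{\Gamma(m+\frac{d+3}2)}{\Gamma(m+1)}\sim K .
\end{equation}
Let $\Pi$ be the orthogonal projection onto the seven \emph{carriers} $Y_{m_a}$. Let $E$ be the projection onto all $Y_{m_a+l}$ with $|l|\leq K^{1/200}$. Those with $l\ne0$ are the \emph{sidebands}. Define
$$
\cZ=\big\{z\in\C^7:\ \big||z_0|^2-1\big|\leq3\eps^3,\quad \big||z_a|^2-\eps^2\big|\leq3\eps^3\ \text{ for }a\geq1\big\},
$$
$$
U(z,\theta)=A\sum_a z_ae^{i\theta_a}Y_{m_a},\qquad U[z](t)=A\sum_az_ae^{-it\lambda_a}Y_{m_a}.
$$

Let $F_n(z)$, $V_n(z)$, $W_n(z)$ be the Fourier coefficients in $\theta\in\T^7$ of $F(U)$, $V(U)$, $W(U)$. They vanish unless $[n]=1,0,2$ respectively, and they have charge $n\cdot\bm$. Put $\chi=e^{-K|y|^2/4}$. Since $|X^\beta Y_m|\lesssim K^{|\beta|/2}\chi$, the chain rule gives
\begin{equation}\label{coeff}
|X^\beta F_n|+|X^\beta V_n|+|X^\beta W_n|\lap K^{|\beta|/2}\chi\qquad(|\beta|\leq2N),
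\end{equation}
and the same holds for their first two derivatives in $z$. We record that
$$
\||y|^i\chi\|\lesssim K^{-i/2}\eta,\qquad \int|y|^i\chi\lesssim K^{-i/2}\eta^2 .
$$

Since $p_a\geq0$, we have $U=Az_0e^{i\theta_0}Y_k(1+w)$ with $w=O(\eps)$. The functions $F,V,W,G$ of $U$ are holomorphic in $(w,\bar w)$, regarded as independent variables, on a fixed polydisc. By Cauchy's estimates, if $M$ is large then the terms with $|n|>M$ contribute $O(K^{-5}\chi)$, together with their $z$-derivatives. This is negligible everywhere below, and all sums are restricted to $|n|\leq M$.

Let $\avg$ denote the mean over the subtorus $\{\sigma\cdot\theta=0\}$. It retains exactly the Fourier coefficients with $n\in\Z\sigma$. Define
$$
H(z)=(A\eta)^{-2}\int\avg G(U(z,\theta))\,dx,\qquad S(z)=k\eta^{-2}\int\avg V(U(z,\theta))\,x_3^2\,dx .
$$
The cluster will evolve by
\begin{equation}\label{ODE}
i\dot z=\partial_{\bar z}H(z),
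\end{equation}
and $S$ will be the strength with which it acts on the previous level. Both functions are invariant under the subtorus. They therefore depend only on
$$
I=\frac1{6\eps^3}\sum\sigma_a|z_a|^2,\qquad \vartheta=\sum\sigma_a\arg z_a,\qquad \bc=\big(|z_a|^2-\sigma_a\eps^3I\big)_a,
$$
and \eqref{ODE} conserves $\bc$. Put $\bc_*=(1,\eps^2,\dots,\eps^2)$.

\begin{lemma}\label{pendulum}
On $\bc=\bc_*$, and in the time variable $\omega\eps^3t$, the equations for $(I,\vartheta)$ converge smoothly to those of a pendulum as $K\to\infty$. They have a hyperbolic equilibrium $(I_*,\pi)$, with exponents $\pm\Lambda$ in the original time, where $\Lambda\sim\omega\eps^3=\omega^{1/10}$.

Let $H_*$ and $S_*$ be the values of $H$ and $S$ there. If $z\in\cZ$ and $|\bc-\bc_*|+|H(z)-H_*|\leq K^{-1/4}$, then $|I|\leq2$ and
\begin{equation}\label{positivity}
S(z)-S_*\geq c\,\omega\eps^6\operatorname{dist}\big((I,\vartheta),(I_*,\pi)\big)^2-K^{-1/200}.
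\end{equation}
Moreover $S\sim\omega$ on $\cZ$.
\end{lemma}

\begin{proof}
Since $\sigma\cdot\bm=0$, we may replace $Y_{m_a}$ by $|Y_{m_a}|$ in the definitions. In particular $H$ and $S$ are even in $\vartheta$. Replacing further each $|Y_{m_a}|$ by $|Y_k|$ changes them, with any fixed number of derivatives, by $\lap\xi/K$. After this second replacement they are also even in $I$ on $\bc=\bc_*$, and
$$
H=\omega\sum_r b_r\avg|w|^{2r},\qquad S=\omega\sum_rb_r'\avg|w|^{2r},\qquad w=\sum_{a\geq1}z_ae^{i\theta_a}.
$$
The coefficients are $O(C^r)$. As $|u|\to\infty$, the functions $G$ and $V$ are asymptotic to positive multiples of $|u|^{2+\alpha}$ and $|u|^\alpha$. Rescaling $y$ by $\sqrt k$ and using dominated convergence, we find constants $b,b'>0$ such that
$$
b_r\to b\binom{1+\alpha/2}{r}^2,\qquad b_r'\to b'\binom{\alpha/2}{r}^2 .
$$
In particular $S\sim\omega$. Now
$$
\avg|w|^2=\sum|z_a|^2,\qquad \avg|w|^4=2\Big(\sum|z_a|^2\Big)^2-\sum|z_a|^4,
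$$
with sums over $a\geq1$. Also $\avg|w|^6$ is $72\Re(z_1z_2z_3\bar z_4\bar z_5\bar z_6)$ plus a cubic polynomial in the $|z_a|^2$. So, up to additive constants, $H=\omega\eps^6\mathsf h$ and $S=\omega\eps^6\mathsf s$ on $\bc=\bc_*$, where
$$
\mathsf h=-6b_2I^2+72b_3\cos\vartheta+o(1),\qquad \mathsf s=-6b_2'I^2+72b_3'\cos\vartheta+o(1)
$$
smoothly in $(I,\vartheta)$. The equations of motion are $\dot I=\omega\eps^3\partial_\vartheta\mathsf h$ and $\dot\vartheta=-\omega\eps^3\partial_I\mathsf h$. This gives the equilibrium. It also gives $|I|\leq2$, since $\lim b_3/b_2<1/9$. By the approximate symmetry in $I$, both $I_*$ and $\nabla\mathsf s(I_*,\pi)$ are $O(K^{-1/100})$.

In the limit, $(b_3'/b_3)/(b_2'/b_2)=(4-\alpha)^2/(2-\alpha)^2>1$. Fix a constant $\iota$ strictly between the limits of $b_2'/b_2$ and $b_3'/b_3$. Then $\mathsf s-\iota\mathsf h$ tends to a combination of $I^2$ and $\cos\vartheta$ with positive coefficients. This function has a nondegenerate strict global minimum at $(0,\pi)$, and \eqref{positivity} follows.
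\end{proof}

We end this section by removing the nonresonant forcing terms.

\begin{lemma}\label{correctors}
There are functions $h_n(z)$ such that
\begin{equation}\label{corr}
F(U[z])=A\sum_a\partial_{\bar z_a}H(z)\,e^{-it\lambda_a}Y_{m_a}+\sum_ne^{-it\Omega_n}(\Delta+\Omega_n)h_n(z)+\mathrm{err},
\end{equation}
where $h_n$, $\mathrm{err}$ and their first two $z$-derivatives are $\lap K^{-1}\eta$ in $L^2$.

If $f$ is odd and $\|f\|_{C^3}+\|\partial_tf\|_{C^3}\leq A$, then also
$$
F'(U[z])f=\sum_ne^{-it\Omega_n}(\Delta+\Omega_n)h_n'(z,t)+\mathrm{err}',
$$
where $h_n'$, its first derivatives in $(z,t)$, and $\mathrm{err}'$ are $\lap K^{-1}\eta$ in $L^2$.
\end{lemma}

\begin{proof}
By \eqref{coeff}, $\|\cN^2F_n\|\lap K^2\eta$. So the part of $F_n$ in the modes with $\nu>K^{1/2}$ can be put into the error. For the other modes, with $m=n\cdot\bm$,
$$
\lambda(m,\nu)-\Omega_n=\xi^2\big((n\cdot p)^2-n\cdot p^2\big)+\nu(2\tilde m+\nu).
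$$
The last term is $O(K^{3/2})=o(\xi^2)$. Hence the sum has size at least $K$, unless both terms vanish. In that case $\nu=0$, and $n\in e_a+\Z\sigma$ by Lemma \ref{hexagon}. These components add up to the first sum in \eqref{corr}. On the others we invert $\Delta+\Omega_n$.

Next let $g$ be $V_nf$ or $W_n\bar f$. Since $f$ is odd, $|f|$ and $|\partial_\varphi f|$ are $\lesssim A|x_3|$. So \eqref{coeff} gives
$$
\|g\|\lap K^{-1/2}\eta,\qquad \|(\Delta+(n\cdot\bm)^2)g\|\lap K^{1/2}\eta .
$$
Up to an admissible error, $g$ is thus spectrally supported within $K^{3/2}$ of $(n\cdot\bm)^2$. We have $|(n\cdot\bm)^2-\Omega_n|\gtrsim\xi^2$ unless $[n]=n\cdot p=n\cdot p^2=0$, so apart from that case we can invert $\Delta+\Omega_n$. In that case $\Omega_n=0$, and we invert $\Delta$ on the eigenvalues larger than $K^{1/2}$. By Bernstein's inequality the rest of $g$ has norm
$$
\lesssim K^{d/8}\|g\|_{L^1}\lap K^{\frac d8-\frac12}\eta^2\lesssim K^{-1}\eta,
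$$
because $d\geq6$.
\end{proof}

\section{Linear Estimates}\label{sec linear}

We call $z(t)\in\cZ$ an \emph{approximate orbit} if $|\dot z|\lap1$ and there is a curve $z^\flat$ with
\begin{equation}\label{approx}
|z-z^\flat|+|i\dot z^\flat-\partial_{\bar z}H(z^\flat)|\leq K^{-2/5}.
\end{equation}
The operator $F'(U[z])$ has size $\omega$, so Gronwall's inequality would cost a factor $e^{C\omega}$. The aim of this section is to replace that factor by a power of $A$.

\subsection{Averaging}
Write the elements of the range of $E$ as
$$
v=\sum v_{a,l}\,e^{-it(\lambda_a+2\tilde m_al)}Y_{m_a+l}.
$$
Let $\cL=E\cL E$ be the real-linear symmetric operator given by
\begin{align*}
(\cL v)_{a,0}&=\sum_b\big(\partial_{z_b}\partial_{\bar z_a}H\,v_{b,0}+\partial_{\bar z_b}\partial_{\bar z_a}H\,\bar v_{b,0}\big),\\
(\cL v)_{a,l}&=\partial_{z_a}\partial_{\bar z_a}H\,v_{a,l}+\partial_{\bar z_a}^2H\,\bar v_{a,-l}\qquad(l\neq0),
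\end{align*}
with $H$ evaluated at $z^\flat(t)$. Put $E^\perp=1-E$. On a subinterval of $[0,T]$ define
$$
\|v\|_*=\sup_t\|v\|+\int\|(1-\Delta)^{-1/1000}\cP v\|\,dt .
$$

\begin{lemma}\label{averaging}
If $z$ is an approximate orbit and $U=U[z]$, then on every subinterval of $[0,T]$
$$
\Big|\int\Re\big\langle\big(F'(U)-\cL-E^\perp V(U)E^\perp\big)v,\psi\big\rangle\,dt\Big|\leq K^{-1/150}\|v\|_*\|\psi\|_* .
$$
\end{lemma}

\begin{proof}
Consider a matrix entry from an eigenvalue $\lambda$ of $-\Delta$ to an eigenvalue $\lambda'$. Its \emph{mismatch} is $\lambda'-\lambda-\Omega_n$ for the operator $v\mapsto V_nv$, and $\lambda'+\lambda-\Omega_n$ for $v\mapsto W_n\bar v$. Lemma \ref{pairs} lists the entries of $W_n$ whose mismatch has size less than $K^{1/100}$.

The entries of $V_n-E^\perp V_nE^\perp$ have one end in the range of $E$. Taking adjoints if necessary, we may suppose that they lead from $(m_a+l,0)$ to some $(m',\nu')$. By \eqref{coeff} and orthogonality of different charges, those with $\nu'>K^{1/2}$ form an operator of norm $\lap K^{-1}$. For the others the mismatch is, with $n'=n+e_a$,
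$$
\xi^2\big((n'\cdot p)^2-n'\cdot p^2\big)+\nu'(2\tilde m'+\nu')+2l\xi\,n\cdot p .
$$
When nonzero, these three terms have sizes at least $\xi^2$, between $K$ and $CK^{3/2}$, and between $\xi$ and $C\xi K^{1/200}=o(K)$. So the mismatch has size at least $\xi$ unless all three vanish. In that case $\nu'=0$, $n\in e_b-e_a+\Z\sigma$, and $l=0$ or $a=b$.

The exceptional entries of $V_n$ and $W_n$ are thus exactly those appearing in $\cL$. We have $\|Y_{m+l}-e^{il\varphi}Y_m\|\lesssim\eta|l|/K$. By this and \eqref{approx}, their sum differs from $\cL$ by an operator of norm $\lap K^{-2/5}$.

What remains is a finite sum of linear or antilinear operators $e^{-it\Omega_n}B(t)$. Here $\|B\|+\|\dot B\|\lap1$, and all mismatches have size at least $K^{1/100}$. Split $B$ smoothly into pieces with mismatch of dyadic size $g$, and let $B_g$ be such a piece divided by the mismatch. Then $B_g$ is the integral of $e^{-it'\Omega_n}e^{-it'\Delta}Be^{it'\Delta}$ against a function of $t'$ with $L^1$ norm $O(1/g)$. So $\|B_g\|+\|\dot B_g\|\lap1/g$. Moreover, $B_g$ involves only eigenvalues $\lesssim K^2+g$. Differentiating $e^{-it\Omega_n}\langle B_gv,\psi\rangle$ in time, we see that the piece contributes
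$$
\lap g^{-1}(K^2+g)^{1/1000}\|v\|_*\|\psi\|_* .
$$
It remains to sum over $g\gtrsim K^{1/100}$.
\end{proof}

From now on $z_*(t)$ denotes a solution of \eqref{ODE} with $(\bc,I,\vartheta)=(\bc_*,I_*,\pi)$.

\begin{lemma}\label{model}
Solutions of $\cP\psi=\cL\psi$ with values in the range of $E-\Pi$ satisfy $\|\psi(t)\|\lap\|\psi(t')\|$ for $t,t'\in[0,T]$. If $z^\flat=z_*$, all solutions with values in the range of $E$ satisfy $\|\psi(t)\|\lap e^{\Lambda|t-t'|}\|\psi(t')\|$.
\end{lemma}

\begin{proof}
Put $\rho_a=|z_a|^2$. The function $H$ depends on $z_0$ only through $\rho_0$. It is a power series in the other $z_a,\bar z_a$, and the coefficients of degree $r$ are $O(\omega C^r)$. Let $H^{\rm av}(\rho)$ be its average over all the angles. The remaining monomials have degree at least $6$. Define, along $z^\flat$,
$$
\mu_0=\rho_0\partial_{\rho_0}^2H\sim\omega,\qquad \mu_a=\rho_a\partial^2_{\rho_a}H^{\rm av}\sim\omega\eps^2\quad(a\geq1).
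$$
These quantities are positive, by the expansion in Lemma \ref{pendulum} and the strict convexity of $G$ in $|u|^2$. This is where the defocusing sign is used. Since $|\dot\rho_a|\lesssim\omega\eps^6$ and $|\dot\vartheta|\lesssim\omega\eps^3$, we have $|\dot\mu_a|\lesssim\omega\eps^4\mu_a\lesssim\mu_a$.

Fix $a$ and $l\neq0$, and write $\psi_{a,l}=z_a^\flat\beta_l$. The equation becomes
$$
i\dot\beta_l=l^2\beta_l+\mu_a(\beta_l+\bar\beta_{-l})+O(g_a)(|\beta_l|+|\beta_{-l}|),
$$
where $g_0=K^{-2/5}$ and $g_a=\omega\eps^4$ for $a\geq1$. Consider
$$
Q=(l^2+2\mu_a)|\beta_l+\bar\beta_{-l}|^2+l^2|\beta_l-\bar\beta_{-l}|^2 .
$$
It would be conserved if $\mu_a$ were constant and $g_a=0$. Therefore $|\dot Q|\lesssim(1+g_a\sqrt{\mu_a})Q$. Our choice of $\eps$ gives $\omega\eps^4\sqrt{\omega\eps^2}=1$. So $|\dot Q|\lesssim Q$, which proves the first claim.

On the carriers the equation is the linearization of \eqref{ODE}. Along $z_*$ it is triangular. The variation of $\bc$ is constant, that of $(I,\vartheta)$ solves a system with exponents $\pm\Lambda$, and those of the six other angles are found by integration. This proves the second claim.
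\end{proof}

\subsection{Stability bounds}
In the next two statements, the letter $L$ denotes operators of the form $v\mapsto Vv+W\bar v$ with $V$ real, and $|L|=|V|+|W|$. We write $\Pi_{\leq j}=\Pi_1+\dots+\Pi_j$.

\begin{proposition}\label{stability}
Let $z_1,\dots,z_j$ be approximate orbits at levels $1,\dots,j$ on $[t_0,t_1]\subset[0,T]$, and put $L_i=F'(U_i[z_i])$. Let $L=L^{(j)}$, where $L^{(0)}=F'(u_0)$ and
$$
|L^{(i)}-L^{(i-1)}-L_i|\leq K_i^{-1/4},\qquad |L^{(i-1)}|\lesssim A_i|x_3|\qquad(1\leq i\leq j).
$$
If $\Pi_{\leq j}v=0$ and $\cP v=(1-\Pi_{\leq j})(Lv+f)$, then
$$
\sup_t\|v\|\lesssim A_j^C\Big(\|v(t_0)\|+\sup_t\|f\|\Big).
$$
\end{proposition}

\begin{proof}
We have $\|x_3E_i\|\lesssim K_i^{-1/2}$ and $\|E_i\|_{L^2\to L^\infty}\leq K_i^C$. The coefficients of $L_i$ are $O(A_i\eta_i)$ in $L^2$. It follows that
\begin{equation}\label{decouple}
\|(L-L_i)E_i\|\lesssim K_i^{-1/4},\qquad \big\||L_i|E_{i'}\big\|\lesssim K_{\max(i,i')}^{-1/4}\quad(i\neq i').
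\end{equation}
Splitting the spectrum at $K_i^{1/4}$ and using Bernstein's inequality, we also get
$$
\|(1-\Delta)^{-1/1000}L_i\|\lesssim K_i^{d/16}A_i\eta_i+\omega_iK_i^{-1/4000},
$$
which is summable in $i$. Hence $\|v\|_*\lesssim\mathcal M:=\sup\|v\|+\sup\|f\|$.

To estimate $E_iv(t)$, solve $\cP\psi=\cL_i\psi$ backwards from a unit vector in the range of $E_i-\Pi_i$. By Lemma \ref{model}, $\|\psi\|_*\lesssim A_i^C$. Then \eqref{duality}, \eqref{decouple} and Lemma \ref{averaging} give
\begin{equation}\label{Epart}
\|E_iv(t)\|\lesssim A_i^C\big(\|v(t_0)\|+\sup\|f\|\big)+K_i^{-1/200}\mathcal M .
\end{equation}

The remainder $v^\circ=(1-\sum_{i\le j} E_i)v$ satisfies $\frac d{dt}\|v^\circ\|^2=2\Re\langle Lv+f,iv^\circ\rangle$. For the contribution of each $L_i$, apply Lemma \ref{averaging} with $\psi=iv^\circ$. The term $\cL_i$ drops out, because $E_iv^\circ=0$. The potential $V(U_i)$ is real, so $\Re\langle V(U_i)v^\circ,iv^\circ\rangle=0$, and its action on the other $E_{i'}v$ is controlled by \eqref{decouple}. Finally, $F'(u_0)$ is bounded and is $O(|x_3|)$. We obtain
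$$
\|v^\circ(t)\|^2\lesssim\|v(t_0)\|^2+\int_{t_0}^t\|v^\circ\|^2+\mathcal M\sup\|f\|+K_1^{-1/150}\mathcal M^2 .
$$
Apply Gronwall's inequality, add \eqref{Epart} for all $i$, and absorb $\mathcal M$, which is possible for large $K_1$.
\end{proof}

\begin{proposition}\label{growth}
Suppose that on a subinterval of $[0,T]$
$$
|L-L'-F'(U[z_*])|\leq K^{-1/5},\qquad |L'|\leq\Lambda/2,\qquad |L'|\lesssim A|x_3| .
$$
Then solutions of $\cP v=Lv$ satisfy $\|v(t)\|\lap e^{\Lambda|t-t'|}\|v(t')\|$ on this interval.
\end{proposition}

\begin{proof}
Say $t>t'=0$. Put $\tilde v=e^{-\Lambda t}v$ and $\mathcal M=\sup_{t\ge0}\|\tilde v\|$, so that $\|\tilde v\|_*\lap\mathcal M$. We repeat the previous proof for a single level. The second part of Lemma \ref{model} gives
$$
\|E\tilde v(t)\|\lap\|v(0)\|+K^{-1/150}\mathcal M .
$$
In the identity for $\frac{d}{dt}\|E^\perp\tilde v\|^2$, the weight produces the term $-2\Lambda\|E^\perp\tilde v\|^2$. This absorbs the contribution of $E^\perp L'E^\perp$, while $\|L'E\|\lap K^{-1/2}$. Thus $\|E^\perp\tilde v(t)\|^2\lap\|v(0)\|^2+K^{-1/150}\mathcal M^2$, and we absorb $\mathcal M$.
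\end{proof}

\section{Superposition of Levels}\label{sec super}

We look for solutions of the form
$$
u=u_0+u_1+\dots+u_J,\qquad u_j=U_j+w_j,\qquad U_j=U_j[z_j(t)].
$$
From here on $z_j\in\C^7$ is the vector of amplitudes of level $j$. Write $u_{\leq j}$ and $u_{<j}$ for the partial sums, including $u_0$, and put $D_j=F(u_{\leq j})-F(u_{<j})$. We impose
\begin{equation}\label{system}
\cP w_j=(1-\Pi_{\leq j})D_j,\qquad \cP U_j=\Pi_j\big(F(u)-F(u_{<j})\big).
\end{equation}
Adding these equations gives
\begin{equation}\label{partial}
\cP u_{\leq j}=F(u_{\leq j})+\Pi_{\leq j}\big(F(u)-F(u_{\leq j})\big).
\end{equation}
In particular $\cP u=F(u)$.

Each level starts with $w_j=0$, with $\bc(z_j)=\bc_*$, and with $(I,\vartheta)$ at distance $O(K_j^{-3/10})$ from the equilibrium. All levels start at time $0$, except that we allow the last one to be absent until a time $t_0$ and to be inserted then. In that case $u$ jumps at $t_0$, and it solves the equation on either side. The system is semilinear with smooth nonlinearity. So it has a unique solution, smooth in $x$ and continuous in the data, which persists as long as it is bounded.

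\begin{proposition}\label{apriori}
The solution exists up to time $T$. Each $z_j$ is an approximate orbit, with $z_j^\flat$ a fixed smooth function of $(t,z_j)$, and
\begin{equation}\label{bounds}
|\bc(z_j)-\bc_*|\lap K_j^{-2/5},\qquad |H(z_j)-H_*|\lap K_j^{-3/10},\qquad \|w_j\|_{R_j,N}\leq K_j^{-9/10}\eta_j .
\end{equation}
\end{proposition}

\begin{proof}
We assume that $z_j\in\cZ_j$ and that the last bound holds for all $j$ on some interval, and we improve both assumptions. By Lemma \ref{sobolev},
\begin{equation}\label{wsup}
\|X^\beta w_j\|_{L^\infty}\leq R_j^{|\beta|/2}K_j^{-1/3}\qquad(|\beta|\leq N).
\end{equation}
Fix $j$, drop it from the notation, and put $f=u_{<j}$. By Lemma \ref{sobolev} and \eqref{partial}, each of the norms
\begin{equation}\label{background}
\|f\|_{C^5},\quad\|\partial_tf\|_{C^3},\quad\|X^\beta f\|_{L^\infty}\ \ (|\beta|\leq N),\quad\|X^\beta f\|\ \ (|\beta|\leq2N)
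\end{equation}
is at most $K_{j-1}^C\leq A$. (For $j=1$ they are $O(1)$.) In particular $|f|\lesssim A|x_3|$.

\emph{The amplitudes.} We have $|D_j-F(U)|\lesssim|U||f|+A|w|$, and $\|F(u)-F(u_{\leq j})\|\lesssim A_{j+1}^2\eta_{j+1}$. Hence
$$
\|\cP U-\Pi F(U)\|\lap K^{-1/2}\eta,
$$
and in particular $|\dot z|\lap1$. Define $z^\flat$ by $U[z^\flat]=U[z]-\Pi\sum e^{-it\Omega_n}h_n(z)$. Since
\begin{equation}\label{Ph}
\cP(e^{-it\Omega}h)=e^{-it\Omega}\big((\Delta+\Omega)h+i\partial_th\big),
\end{equation}
Lemma \ref{correctors} gives \eqref{approx}. The first two bounds in \eqref{bounds} follow, because \eqref{ODE} conserves $\bc$ and $H$. By Lemma \ref{pendulum}, $|I|\leq2$. So $z$ stays in the interior of $\cZ$.

\emph{The remainder in $L^2$.} By Taylor's formula and $F(0)=F'(0)=0$,
$$
D_j=Lw+F(U)+F'(U)f+O(|U||f|^2),\qquad L=\int_0^1F'(f+U+t'w)\,dt' .
$$
The last term is $\lap K^{-1}\eta$ in $L^2$. By Lemma \ref{correctors} and \eqref{Ph}, there is $w^\sharp$ in the range of $1-\Pi_{\leq j}$ with
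$$
\|w^\sharp\|+\big\|\cP w^\sharp-(1-\Pi_{\leq j})(F(U)+F'(U)f)\big\|\lap K^{-1}\eta .
$$
The operator $L$ satisfies the hypotheses of Proposition \ref{stability}, with $L^{(i)}=F'(u_{\leq i})$ for $i<j$. Indeed,
$$
|L^{(i)}-L^{(i-1)}-L_i|\lesssim|w_i|+|U_i||u_{<i}|\lesssim K_i^{-1/3}.
$$
Applying that proposition to $w-w^\sharp$, we get $\|w\|\lap K^{-1}\eta$.

\emph{Derivatives of the remainder.} The operator $\cN$ commutes with $\cP$ and $\Pi_{\leq j}$. By the chain rule, $\cN^ND_j-F'(u_{\leq j})\cN^Nw$ is a sum of products of derivatives $X^\beta f$, $X^\beta U$, $X^\beta w$, of total order at most $2N$, with coefficients $O(A)$. No product consists of a single derivative of $w$, and at most one factor has order greater than $N$.

Suppose a product contains no derivative of $w$, or contains a derivative of $f$ of order greater than $N$. Then it is $\lap K^N=R^NK^{-2d}$ in $L^2$. In any other product, put the highest derivative of $w$ in $L^2$ and the other factors in $L^\infty$. Compared with $R^{|\beta|/2}$, a second factor $X^\beta w$ gains $K^{-1/3}$ by \eqref{wsup}, and a factor $X^\beta U$ or $X^\beta f$ gains $(K/R)^{1/2}$. So all products are $\lap K^{-\kappa/2}R^NK^{-9/10}\eta$ in $L^2$. Proposition \ref{stability}, now with $L=F'(u_{\leq j})$, gives the same bound for $\cN^Nw$. This closes the argument.
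\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec proof}

\subsection{Balancing the pendulums}
Let $\mathsf x=(\mathsf x_+,\mathsf x_-)$ be the coordinates of $(I-I_*,\vartheta-\pi)$ along the unstable and stable directions, evaluated at $z^\flat$. By Lemma \ref{pendulum} and Proposition \ref{apriori},
$$
\dot{\mathsf x}_\pm=\pm\Lambda\big(\mathsf x_\pm+O(|\mathsf x|^2+K^{-1/3})\big).
$$
Put $\delta=K^{-3/10}$, and let $c_0>0$ be a small constant. As long as $|\mathsf x|\leq c_0$, the condition $|\mathsf x_-|\leq\max(|\mathsf x_+|,\delta)$ is preserved. Under this condition, once $|\mathsf x_+|\geq\delta$, the coordinate $\mathsf x_+$ keeps its sign and grows at least like $e^{\Lambda t/2}$.

We say that a level \emph{falls} when $|\mathsf x_+|$ first exceeds $\delta$. Until then $|\mathsf x|\lesssim\delta$. Afterwards $|\mathsf x|$ reaches $c_0$ within time $O(\Lambda^{-1}\log K)$, and on the way it spends time $\gtrsim\Lambda^{-1}$ above $c_0/2$.

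\begin{lemma}\label{balance}
For every $J$ there is a solution with $J$ levels, all starting at time $0$, in which no level falls on $[0,T]$.
\end{lemma}

\begin{proof}
Start $z_j$ at a point with unstable coordinate $\mathsf y_j\in[-2\delta_j,2\delta_j]$ and stable coordinate $0$, depending continuously on $\mathsf y_j$. Passing to $z_j^\flat$ changes these coordinates by $o(\delta_j)$. Let $O_j^\pm$ be the set of $\mathsf y$ in the cube for which level $j$ reaches $\pm\mathsf x_+>\delta_j$ while remaining in $|\mathsf x|<c_0$.

The sets $O_j^+$ and $O_j^-$ are relatively open and disjoint, and they contain the faces $\mathsf y_j=2\delta_j$ and $\mathsf y_j=-2\delta_j$. Consider the $J$ continuous functions
$$
\operatorname{dist}(\mathsf y,(O_j^+)^c)-\operatorname{dist}(\mathsf y,(O_j^-)^c).
$$
The $j$th has opposite signs on the $j$th pair of faces. By the Poincar\'e--Miranda theorem they have a common zero, and this point lies in none of the $O_j^\pm$.
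\end{proof}

\subsection{Transmission from one level to the previous one}
Let $u$ be the solution given by Lemma \ref{balance}, and fix $t_0<T$. Let $u'$ be the solution of \eqref{system} that coincides with $u$ before $t_0$, and in which a level $J+1$ is inserted at time $t_0$. Put $T_j=\Lambda_j^{-1/2}$.

\begin{proposition}\label{domino}
If $j\leq J$ and $t_0+T_j\leq T$, then level $j$ of $u'$ falls by time $t_0+T_j$.
\end{proposition}

\begin{proof}
We use downward induction on $j$, and translate time so that $t_0=0$. Suppose that level $j$ of $u'$ does not fall on $[0,T_j]$. Put
$$
f=u_{\leq j},\qquad f'=u'_{\leq j},\qquad L=\int_0^1F'\big(f+t'(f'-f)\big)\,dt',\qquad \Lambda=\Lambda_j .
$$
We shall test $u'-u$ against a decaying solution of $\cP\psi=L\psi$.

\emph{Step 1: the test function.} In this step $K,A,\eta$ refer to level $j$. The velocities of the six angles complementary to $\vartheta$ depend only on $(\bc,I,\vartheta)$. Hence $z_j$ and $z_j'$ both stay within $\lap\delta$ of one orbit $z_*$. Let $L'$ be defined like $L$, with $u_{<j},u'_{<j}$ in place of $f,f'$. Then $|L'|\lesssim\omega_{j-1}\ll\Lambda$ (or $|L'|\lesssim1$ if $j=1$). By \eqref{wsup} and \eqref{background}, Proposition \ref{growth} applies to $L$.

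Let $g(t)$ be the exponentially decaying solution of the linearization of \eqref{ODE} along $z_*$. It does not vary $\bc$, so we can normalize it by
\begin{equation}\label{normal}
2\Re(z_{*,a}\bar g_a)=\pm\sigma_ae^{-\Lambda t}.
\end{equation}
The sign is chosen below. We have $|g|\lap e^{-\Lambda t}$. Put $\psi_0=\sum g_ae^{-it\lambda_a}Y_{m_a}$, and let $\psi$ solve $\cP\psi=L\psi$ with $\psi(T_j)=\psi_0(T_j)$.

Differentiating \eqref{corr} in the direction $g$ produces a corrector $\psi^\sharp$ such that
$$
\|\psi^\sharp\|+\|(\cP-L)(\psi_0+\psi^\sharp)\|\lap K^{-1/5}\eta e^{-\Lambda t}.
$$
By Proposition \ref{growth} and Duhamel's formula, applied backwards from $T_j$, we get $\|\psi-\psi_0\|\lap K^{-1/5}\eta e^{-\Lambda t}$.

By \eqref{wsup} and \eqref{background}, $|X^\beta L|\lap R^{|\beta|/2}$ for $|\beta|\leq N$. With $R'=K^{1+2\kappa}$ this gives
$$
\|[\cN^{N/2},L]\psi\|\lap K^{-\kappa/2}R'^{N/2}\|\psi\|_{R',N/2}.
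$$
We apply Proposition \ref{growth} to $\cN^{N/2}\psi$ and absorb the commutator. The result is $\|\psi\|_{R',N/2}\lap\eta e^{-\Lambda t}$. Consequently $\|\psi-\psi_0\|_{K^{1+3\kappa},N/2}\lap K^{-1/5}\eta e^{-\Lambda t}$. Lemma \ref{sobolev} now yields
$$
\|\tau(\psi-\psi_0)\|_{L^2(\T)}\leq K^{1/3}e^{-\Lambda t},\qquad \|\tau(f'-U[z_*])\|_{L^2(\T)}\leq K^{1/3}.
$$
Since $\tau Y_m=c_me^{im\varphi}$, we deduce from \eqref{normal} that
$$
\Theta(t):=\frac1{2\pi}\Re\int_\T\tau f'\,\overline{\tau\psi}\,d\varphi=e^{-\Lambda t}\Big(\pm\frac A2\sum_a\sigma_ac_{m_a}^2+O(A^CK^{5/6})\Big).
$$
By \eqref{cm}, $c_m^2$ is a smooth function of $m$ which behaves, with its derivatives, like a multiple of $\eta^2m^{(d+1)/2}$. By \eqref{moments} and Taylor's formula,
$$
\Big|\sum_a\sigma_ac_{m_a}^2\Big|\sim K(\xi/K)^3\sim K^{47/50}.
$$
This dominates the error. With the right sign in \eqref{normal} we conclude that
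\begin{equation}\label{Theta}
e^{-\Lambda t}\leq\Theta(t)\leq A_{j+1}e^{-\Lambda t},\qquad \|\psi\|_{C^5}+\|\partial_t\psi\|_{C^3}\leq A_{j+1}e^{-\Lambda t}.
\end{equation}

\emph{Step 2: a crude bound for $f'-f$.} From now on $K,k,A,\eta,\omega,\eps,U,w,z$ and $\lap$ refer to level $j+1$. For both solutions,
$$
\|\Pi_{\leq j}(F(u)-F(f))\|\leq K_j^C\|F(u)-F(f)\|_{L^1}\lap K^{-9/10}\eta .
$$
Since $f'(0)=f(0)$, equation \eqref{partial} and Proposition \ref{growth} give
\begin{equation}\label{crude}
\|f'-f\|\lap K^{-9/10}\eta\, e^{\Lambda t},\qquad \|\tau(f'-f)\|_{L^2(\T)}\lap K^{-1}e^{\Lambda t}.
\end{equation}
The second bound follows from the first, \eqref{background}, and Lemma \ref{sobolev} with $K^{1/d}$ in place of $R$.

\emph{Step 3: the action of level $j+1$.} Put $\cR=F(u)-F(f)-L(u-f)$, and define $\cR'$ in the same way from $u',f'$. Then
\begin{equation}\label{difference}
\cP(u'-u)=L(u'-u)+\cR'-\cR .
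\end{equation}
We claim that
\begin{equation}\label{signal}
\int_0^{T_j}\Re\langle\cR,\psi\rangle\,dt=\frac{\eta^2}{k}\Big(\int_0^{T_j}S(z)\,\Theta\,dt+O(A^CK^{-2/5})\Big),
\end{equation}
and likewise for $\cR'$ and $z'$. If $j=J$, then $\cR=0$, and $S(z)$ is to be read as $0$.

The levels beyond $j+1$ contribute $O(K^{-d})$ to $\cR$ in $L^2$, which is negligible. Apart from them, Taylor's formula gives
$$
\cR=F(U)+F'(U)f+O\big(|U||f|^2+|U||w|+|w|^2+|f'-f||U+w|\big).
$$
We pair this with $\psi$. Recall that $f$ and $e^{\Lambda t}\psi$, with their derivatives in $\varphi$ and $t$, are $\lap|x_3|$. By \eqref{bounds} and \eqref{crude}, the four error terms contribute $\lap\eta^2$ times $K^{-3/2}$, $K^{-7/5}$, $K^{-9/5}$ and $K^{-7/5}$ respectively.

Expand $F(U)$ and $F'(U)$ in Fourier series, and use \eqref{coeff}. The coefficients $F_n$ and $W_n$ have charge $\sim K$. After one integration by parts in $\varphi$, they contribute $\lap K^{-3/2}\eta^2$. The same holds for $V_n$ if $n\cdot p\neq0$, since its charge then has size at least $\xi$. If $n\cdot p=0$ and $n\cdot p^2\neq0$, then $|\Omega_n|\geq\xi^2$, and we integrate by parts in $t$ instead.

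By Lemma \ref{hexagon}, only $n\in\Z\sigma$ remains. These terms add up to $\avg V(U)$, which does not depend on $\varphi$. Near the circle,
$$
f\bar\psi=x_3^2\big(\tau f\,\overline{\tau\psi}+O(A^2|y|)\big).
$$
By \eqref{crude} we may replace $\tau f$ by $\tau f'$. The definition of $S$ now gives \eqref{signal}.

\emph{Step 4: the contradiction.} Integrate \eqref{duality} over $[0,T_j]$ with $v=u'-u$, using \eqref{difference} and the symmetry of $L$. The boundary term at $T_j$ is $\lap e^{-\sqrt\Lambda}$, which is smaller than any fixed power of $K^{-1}$. At time $0$, the difference $v$ is the inserted cluster. For $j=J$, its pairing with $\psi$ is $\lap K^{-3/2}\eta^2$, as for $F_n$. For $j<J$ it is negligible. So \eqref{signal} yields
\begin{equation}\label{small}
\Big|\int_0^{T_j}\big(S(z')-S(z)\big)\Theta\,dt\Big|\lap K^{-2/5}.
\end{equation}

If $j=J$, then $S(z')-S(z)\sim\omega$, and \eqref{small} contradicts \eqref{Theta}.

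Let $j<J$. Level $j+1$ of $u$ never falls, so $|S(z)-S_*|\lap K^{-3/10}$. By \eqref{positivity} and \eqref{bounds}, we have $S(z')-S(z)\geq-2K^{-1/200}$ at all times, whatever the pendulum of $u'$ does. By the induction hypothesis, level $j+1$ of $u'$ falls by time $T_{j+1}$. Hence $S(z')-S(z)\gtrsim\omega\eps^6$ on an interval of length $\gtrsim(\omega\eps^3)^{-1}$ contained in $[0,2T_{j+1}]\subset[0,1/\Lambda]$. By \eqref{Theta}, the integral in \eqref{small} is at least
$$
c\,\eps^3-2AK^{-1/200}\gtrsim A^{-1},
$$
which is again a contradiction.
\end{proof}

\subsection{Passage to the limit}
By \eqref{bounds}, \eqref{wsup} and $\|v\|_{H^s}\lesssim\|\cN^sv\|$, every level of every solution above satisfies
$$
\|u_j\|_{\cB}\lesssim A_j\big(K_j^s\eta_j+\eta_j^{2/q}\big)\lesssim K_j^{-c},
$$
where $c>0$ by \eqref{gamma}. These bounds are summable, and their sum tends to $0$ as $K_1\to\infty$. For fixed $j$, the functions $u_j$ are bounded in $H^N$ and Lipschitz in time with values in $L^2$, uniformly in $J$.

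By the Arzel\`a--Ascoli theorem and a diagonal argument, a subsequence of the solutions from Lemma \ref{balance} converges level by level. It therefore converges in $C([0,T];\cB)$, and we call the limit $u$. For each $t_0$, a further subsequence of the modified solutions $u'$ converges in the same way, and we call the limit $u^{t_0}$. The inserted level tends to $0$ in $\cB$. So $u^{t_0}$ is a continuous solution on $[0,T]$, and it equals $u$ on $[0,t_0]$. Assertion (3) holds by construction. Assertion (2) follows from it, since mass and energy are continuous on $\cB$.

It remains to separate the two solutions. Let $j$ be so large that $t_0+2T_j\leq T$. By Proposition \ref{domino}, level $j$ of each $u'$ reaches $|\mathsf x|=c_0$ at some time in $[t_0,t_0+2T_j]$. At that time $\|U_j'-U_j\|\gtrsim A_j\eps_j^3\eta_j\geq\eta_j$. On the other hand $\Pi_ju=U_j+\Pi_ju_{<j}$, and $\|\Pi_ju_{<j}\|\lesssim A_jK_j^{-N}$ by \eqref{background}. Letting $J\to\infty$, we obtain
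$$
\sup_{t_0\leq t\leq t_0+2T_j}\|u^{t_0}(t)-u(t)\|\gtrsim\eta_j>0 .
$$
Since $T_j\to0$, this proves (1) and completes the proof of Theorem \ref{main}. \qed

\section{Further Results and Remarks}\label{sec further}

\subsection{Dependence on the data}
Take $t_0=0$ and interlace the two approximating sequences. This gives smooth data that converge in $H^s$, whose solutions are smooth on $[0,T]$, and whose solutions do not converge as distributions on $(0,t_1)\times S^d$ for any $t_1>0$. Hence the flow on smooth data has no continuous extension to any neighborhood of the origin in $H^s(S^d)$, $1\leq s<\frac{d-1}4$. Restricting the class of solutions cannot restore well-posedness.

\subsection{Products}
A solution on $S^d$ is also a solution on $S^d\times M'$ for every closed manifold $M'$. So uniqueness in $C_tH^1$ fails on all such products when $d\geq6$.

\subsection{Limits of the method}
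The proof differentiates $F$ many times, and it does not cover the pure power $|u|^\alpha u$. The reflection symmetry is used to make the lower levels vanish on the great circle, and we do not know whether Corollary \ref{dense} holds in the whole of $H^1(S^d)$. On $S^5$, beams of bounded energy have bounded amplitude, and the argument gives nothing in the energy space.

\end{document}
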